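# HAMILTONIAN VOLUME MINIMIZING SUBMANIFOLDS IN PRODUCTS OF KAEHLER MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Using linear symplectic reduction and a maximum principle on the Siegel disc, we show that the Crofton inequality for Lagrangian submanifolds is multiplicative under products. As applications, we prove that the product of $n$ equators in $(S^2)^n$, and more generally every real form of a product of complex projective spaces, has the least volume in its Hamiltonian isotopy class. The minimizer is unique up to isometry.

*Mathematics Subject Classification:* 53C42, 53D12, 53C65.

## 1. Introduction

Let $(M,\omega,J)$ be a Kaehler manifold and $L\subset M$ a closed Lagrangian submanifold. Following [O1,2], $L$ is called $H$-minimal if its volume is stationary under Hamiltonian deformations. It is called *Hamiltonian volume minimizing* if
$$
\operatorname{Vol}(\varphi(L))\ge \operatorname{Vol}(L)
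$$
for every Hamiltonian diffeomorphism $\varphi$ of $M$. The basic example is due to Kleiner and Oh.

**Proposition 1.1.** ([O1]) *The totally geodesic $RP^n\subset CP^n$ is Hamiltonian volume minimizing.*

Many $H$-minimal submanifolds are now known, and symmetry reduction produces them in every dimension ([D]). It is much harder to find the minima of the variational problem. Oh conjectured that the fixed point set of an anti-holomorphic isometric involution of a Kaehler–Einstein manifold is a minimum, provided that it is Einstein with positive Ricci curvature ([O1], see also [IOS]). He made similar conjectures for the Clifford torus in $CP^n$ and for product tori in $C^n$ ([O1,2]). In 2003, Iriyeh, Ono and Sakai [IOS] proved the minimizing property for the product of two equators in $S^2\times S^2$. Iriyeh, Sakai and Tasaki [IST] proved it for the totally geodesic sphere in the complex quadric, using an estimate of Lê [Le]. On the other hand, most product tori in $C^n$, $n\ge3$, are not minimizing ([V], [IO]). Apart from submanifolds which minimize volume in their homology class, these are the positive results that we know of in the literature. In particular, the question has remained open for three equators in $(S^2)^3$ and for $RP^2\times RP^2\subset CP^2\times CP^2$.

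The aim of this paper is to treat products with any number of factors. A *real form* of a Hermitian symmetric space of compact type is the nonempty fixed point set of an anti-holomorphic isometric involution. It is a connected, totally geodesic Lagrangian submanifold ([T]). We consider the following real forms of rank one:

- **(R)** $RP^n\subset CP^n$, $n\ge1$;
- **(S)** $S^n\subset Q_n$, $n\ge2$, where $Q_n$ is the complex quadric;
- **(C)** $CP^n=\{(x,\bar x)\}\subset CP^n\times CP^n$, $n\ge1$;
- **(H)** $HP^n\subset Gr_2(C^{2n+2})$, $n\ge1$.

**Main Theorem.** *Let $L_i\subset M_i$, $1\le i\le r$, be real forms from this list. Equip $M=M_1\times\cdots\times M_r$ with its symmetric Kaehler–Einstein metric, and set $L=L_1\times\cdots\times L_r$. Then*
$$
\operatorname{Vol}(\varphi(L))\ge\operatorname{Vol}(L)
$$
*for every Hamiltonian diffeomorphism $\varphi$ of $M$. Equality holds if and only if $\varphi(L)$ is the image of $L$ under a holomorphic isometry.*

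In particular, the Clifford torus of $(CP^1)^n$ is Hamiltonian volume minimizing for every $n$, although it is null-homologous. Oh's conjecture on real forms holds for all products of complex projective spaces, even without the Einstein assumption on $L$.

As in the proof of Kleiner and Oh, we count the intersections of $\varphi(L)$ with the isometric copies of $L$. Floer theory bounds this number from below, and the Crofton formula expresses its average as an integral over $\varphi(L)$. The difficulty is that the integrand depends on the tangent plane, which need not split along the factors. For $(S^2)^n$, the Lagrangian planes modulo isotropy depend on $n(n-1)/2$ parameters, and [IOS] treats the case of one parameter by explicit computation.

We avoid computing the integrand. We write it as the mean absolute value of a determinant, and extend it from the Lagrangian Grassmannian to the Siegel disc. Symplectic reduction then removes one factor at a time, and the maximum principle shows that split planes are extremal. This gives a product theorem for arbitrary real forms (Theorem 2.7). In §3 we find the maximum of the integrand for the four families above. In §4 we complete the proof and give some consequences.

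## 2. Reduction of the Crofton Formula

Let $W$ be a Hermitian vector space of complex dimension $N$. Denote by $\mathcal D(W)$ the set of symmetric complex bilinear forms $S$ on $W$ with $|S(x,y)|\le|x||y|$. In a unitary basis these are the symmetric matrices of operator norm at most one, so $\mathcal D(W)$ is the closed Siegel disc. Let $\mathcal U(W)\subset\mathcal D(W)$ consist of the forms whose matrix is unitary. The absolute value of the determinant of a form does not depend on the unitary basis. By Takagi's factorization, every $S\in\mathcal D(W)$ is diagonal in some unitary basis, with entries in $[0,1]$.

For a Lagrangian plane $P\subset W$, let $S_P$ be the complex bilinear extension to $W=P\oplus JP$ of the Euclidean inner product of $P$. Then $P\mapsto S_P$ is a bijection from the Lagrangian Grassmannian onto $\mathcal U(W)$. For two Lagrangian planes $P$ and $Q$, let $|P\wedge Q|$ be the volume of the parallelepiped spanned by orthonormal bases of $P$ and $Q$.

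**Lemma 2.1.** $|P\wedge Q|=2^{-N}|\det(S_P-S_Q)|$.

*Proof.* There is an orthonormal basis $\{e_j\}$ of $Q$ such that $P$ is spanned by vectors $e^{i\theta_j}e_j$. In this basis $S_Q=I$ and $S_P=\operatorname{diag}(e^{-2i\theta_j})$. Both sides equal $\prod_j|\sin\theta_j|$. ∎

For a probability measure $\nu$ on $\mathcal U(W)$, set
$$
F_\nu(S)=\int|\det(S-T)|\,d\nu(T),\qquad m(\nu)=\max_{S\in\mathcal D(W)}F_\nu(S).\tag{1}
$$
The function $F_\nu$ is continuous and plurisubharmonic. We need only the following form of the maximum principle.

**Lemma 2.2.** *The maximum $m(\nu)$ is attained on $\mathcal U(W)$.*

*Proof.* Write a maximum point as $\operatorname{diag}(s_1,\dots,s_N)$. The determinant in (1) is affine in each $s_j$, so $F_\nu$ is a convex function of each $s_j$ on the closed unit disc of $C$. If $|s_j|<1$, this function has an interior maximum and is therefore constant. So we may replace the entries by $1$, one after another. ∎

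Now let $W=W_1\oplus W_2$ be an orthogonal sum, and write
$$
S=\begin{pmatrix}A&B\\ B^t&D\end{pmatrix}\in\mathcal D(W).
$$
The block $A=S|_{W_1}$ belongs to $\mathcal D(W_1)$. In general it is not unitary, even if $S$ is. This is the reason for working on the whole disc.

**Lemma 2.3.** *Let $T_1\in\mathcal U(W_1)$ with $\det(A-T_1)\ne0$, and set*
$$
S'=D+B^t(T_1-A)^{-1}B.
$$
*Then $S'\in\mathcal D(W_2)$, and $S'$ is unitary if $S$ is. For every $T_2\in\mathcal U(W_2)$,*
$$
\det(S-T_1\oplus T_2)=\det(A-T_1)\det(S'-T_2).\tag{2}
$$

*Proof.* Clearly $S'$ is symmetric, and (2) is the Schur complement formula. Given a column vector $y$, set $x=(T_1-A)^{-1}By$. The matrix $S$ maps $(x,y)$ to $(T_1x,S'y)$. Hence
$$
|x|^2+|S'y|^2\le|x|^2+|y|^2,
$$
with equality if $S$ is unitary. ∎

*Remark 2.1.* If $S=S_P$ and $T_1=S_{Q_1}$, then $S'$ represents the symplectic reduction of $P$ by the coisotropic subspace $Q_1\oplus W_2$. This description of linear reduction by fractional linear maps is classical (cf. [N]). What matters for us is that the first factor in (2) depends only on $A$ and $T_1$.

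**Proposition 2.4.** *Let $W=W_1\oplus\cdots\oplus W_r$ be an orthogonal sum, and let $\nu_i$ be a probability measure on $\mathcal U(W_i)$. Let $\nu$ be the distribution of $T_1\oplus\cdots\oplus T_r$, where the $T_i$ are independent with distributions $\nu_i$. Then, for every $S\in\mathcal D(W)$ and every $i$,*
$$
F_\nu(S)\le F_{\nu_i}(S|_{W_i})\prod_{j\ne i}m(\nu_j).\tag{3}
$$
*Consequently $m(\nu)=\prod_i m(\nu_i)$.*

*Proof.* First let $r=2$ and $i=1$. By continuity we may assume $\|S\|<1$. Then $A-T_1$ is invertible for every $T_1$, and Lemma 2.3 gives
$$
F_\nu(S)=\int|\det(A-T_1)|\,F_{\nu_2}\big(S'(T_1)\big)\,d\nu_1(T_1)\le F_{\nu_1}(A)\,m(\nu_2).
$$
Thus $m(\nu)\le m(\nu_1)m(\nu_2)$. A direct sum of maximum points gives the opposite inequality. The general case follows by induction on $r$, taking $W_i$ as the first summand and the sum of the others as the second. ∎

From now on, $M$ is a Hermitian symmetric space of compact type, of complex dimension $N$, with its symmetric Kaehler–Einstein metric. Let $G$ be the identity component of its isometry group. Since $M$ is simply connected, $G$ consists of Hamiltonian diffeomorphisms.

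An anti-holomorphic isometric involution permutes the irreducible factors of $M$. So every real form is a product $L=L_1\times\cdots\times L_r$, where $L_i$ is either a real form of an irreducible factor or the graph of an anti-holomorphic isometry between two irreducible factors. Let $b(L)=\dim H_*(L;Z_2)$. We need two known results.

**Proposition 2.5.** *Let $L\subset M$ be a real form.*

(a) ([O3], [F]) *If $\varphi$ is a Hamiltonian diffeomorphism and $\varphi(L)$ is transverse to $L$, then $\#(\varphi(L)\cap L)\ge b(L)$.*

(b) ([TT]) *If $g\in G$ and $gL$ is transverse to $L$, then $\#(gL\cap L)=b(L)$.*

Let us indicate how the reducible case follows from the references. Each $L_i$ is monotone with minimal Maslov number at least two, and its Floer homology over $Z_2$ has rank $b(L_i)$. This is due to Oh for irreducible spaces and to Floer for graphs. Since $M$ is Einstein, the monotonicity constants of the $L_i$ agree, so $L$ is monotone too. For product Hamiltonians and product almost complex structures, the Floer complex of $L$ is the tensor product of those of the $L_i$. Its homology therefore has rank $b(L)$, which gives (a). Part (b) is multiplicative. For a graph it says that an isometry in the identity component whose fixed points are nondegenerate has as many fixed points as the Euler characteristic.

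Fix $o\in L$, let $K\subset G$ be its isotropy group, and put $W=T_oM$. Let $\mathcal O\subset\mathcal U(W)$ be the $K$-orbit of $S_{T_oL}$, and let $\nu$ be the invariant probability measure on $\mathcal O$. Both $\mathcal O$ and $F=F_\nu$ are $K$-invariant, so $G$ transports them to every tangent space of $M$. As $L$ is an orbit of a subgroup of $G$, the set $\mathcal O$ at a point $x$ represents exactly the tangent planes of the submanifolds $gL$ through $x$. By Lemma 2.1, the Poincaré–Crofton formula takes the following form.

**Proposition 2.6.** ([Ho]) *Let $L'\subset M$ be a closed Lagrangian submanifold, and let $dg$ be the Haar probability measure of $G$. Then $L'$ is transverse to $gL$ for almost every $g$, and*
$$
\int_G\#(L'\cap gL)\,dg=c\int_{L'}F(S_{T_xL'})\,dx,\qquad c=\frac{\operatorname{Vol}(L)}{2^N\operatorname{Vol}(M)}.\tag{4}
$$

We define the *Crofton ratio* of $L$ by
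$$
\kappa(L)=\frac{F(S_{T_oL})}{m(\nu)}\le1 .
$$
By Lemma 2.2, the denominator is the maximum of the integrand in (4) over all Lagrangian planes.

**Theorem 2.7.** *Let $L=L_1\times\cdots\times L_r$ be a product of real forms $L_i\subset M_i$. Then $\kappa(L)=\prod_i\kappa(L_i)$, and*
$$
\operatorname{Vol}(\varphi(L))\ge\kappa(L_1)\cdots\kappa(L_r)\operatorname{Vol}(L)
$$
*for every Hamiltonian diffeomorphism $\varphi$ of $M=M_1\times\cdots\times M_r$.*

*Proof.* The group $K$ is the product of the isotropy groups of the $M_i$. Thus $\nu$ is a product measure, and the first assertion follows from Proposition 2.4. Applying Propositions 2.5 and 2.6 to $L$ and to $L'=\varphi(L)$, we get
$$
c\,F(S_{T_oL})\operatorname{Vol}(L)=b(L)\le\int_G\#(L'\cap gL)\,dg\le c\,m(\nu)\operatorname{Vol}(L').\tag{5}
$$
This is the second assertion. ∎

## 3. Real forms of rank one

In this section we show, for each of the four families, that
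$$
F(S)=m(\nu)\quad\text{if and only if}\quad S\in\mathcal O\qquad(S\in\mathcal D(W)).\tag{6}
$$
In particular, their Crofton ratios equal one.

### 3.1. Real projective spaces

Here $W=C^n$ and $K$ acts as $U(n)$, so $\mathcal O=\mathcal U(W)$.

**Lemma 3.1.** *Property (6) holds for $RP^n\subset CP^n$.*

*Proof.* The function $F$ is constant on $\mathcal U(W)$, and this constant is $m(\nu)$ by Lemma 2.2. Suppose that $\operatorname{diag}(s_1,\dots,s_n)$ is a maximum point with $|s_1|<1$. As in the proof of Lemma 2.2, we find that
$$
F(\operatorname{diag}(z,1,\dots,1))=m(\nu)\quad\text{for all }|z|\le1.
$$
The left side has the form $\int|\alpha(T)+\beta(T)z|\,d\nu(T)$. Here $\beta(T)$ is the cofactor of the first diagonal entry, and it is nonzero for $T$ near $-I$. Whenever $\beta\neq0$, the mean of $|\alpha+\beta z|$ over $|z|=1$ is strictly larger than $|\alpha|$. So the left side cannot be constant, a contradiction. ∎

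### 3.2. Spheres

Regard $Q_n$ as the Grassmannian of oriented planes in $R^{n+2}$. The real form $S^n$ consists of the planes containing a fixed unit vector. We may identify $W$ with $C^n$ so that $T_oL=R^n$ and $SO(2)\times SO(n)$ acts by unit scalars and real rotations. Hence $\mathcal O=\{\zeta I:|\zeta|=1\}$, with the uniform measure $d\nu(\zeta)$.

**Lemma 3.2.** *Property (6) holds for $S^n\subset Q_n$, $n\ge2$.*

*Proof.* Let $\lambda_1,\dots,\lambda_n$ be the eigenvalues of the matrix $S$. They satisfy $|\lambda_j|\le1$. The function $\lambda\mapsto\int|\lambda-\zeta|^n\,d\nu(\zeta)$ is rotationally invariant and strictly convex, so it increases strictly with $|\lambda|$. By Hölder's inequality,
$$
F(S)=\int\prod_j|\lambda_j-\zeta|\,d\nu\le\prod_j\Big(\int|\lambda_j-\zeta|^n\,d\nu\Big)^{1/n}\le\int|1-\zeta|^n\,d\nu=F(I).
$$
If equality holds, then every $\lambda_j$ has modulus one and the functions $|\lambda_j-\zeta|$ are proportional. So all the $\lambda_j$ are equal to one number $\lambda$. A triangular matrix of norm at most one with unimodular diagonal entries is diagonal. Hence $S=\lambda I$. ∎

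The use of Hölder's inequality for this family goes back to the estimate of [Le] used in [IST].

### 3.3. Complex and quaternionic projective spaces

We treat these two families together. Put $d=1$ in case (C) and $d=2$ in case (H). In both cases $W=C^{dn}\oplus C^{dn}$. For $k\in U(dn)$, define $T_k\in\mathcal U(W)$ by
$$
T_k\big((x,y),(x',y')\big)=x^tky'+x'^{\,t}ky.
$$

In case (C), $T_oL=\{(x,\bar x)\}$. This plane is invariant under the group $\Gamma=U(1)$ acting by $(x,y)\mapsto(tx,\bar ty)$. The $\Gamma$-invariant elements of $\mathcal U(W)$ are the $T_k$ with $k\in U(n)$.

In case (H), $o$ is a quaternionic line $E\subset C^{2n+2}$ and $W=\operatorname{Hom}(E,E^\perp)\cong C^2\otimes C^{2n}$. The plane $T_oL$ consists of the quaternionic linear maps, and it is invariant under $\Gamma=SU(E)$. The $\Gamma$-invariant elements of $\mathcal U(W)$ are the $T_k$ with $k\in U(2n)$ skew-symmetric.

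In both cases $K$ normalizes $\Gamma$ and is transitive on these forms. Thus
$$
\mathcal O=\{S\in\mathcal U(W): S\text{ is }\Gamma\text{-invariant}\}.\tag{7}
$$

**Lemma 3.3.** *Property (6) holds in cases (C) and (H).*

*Proof.* We use induction on $n$, and write $F_n$ and $m_n$ for $F$ and $m(\nu)$. If $n=1$, then $\mathcal O$ consists of the unit multiples of a single unitary form on $C^{2d}$, and Lemma 3.2 applies. Let $n\ge2$ and $S\in\mathcal D(W)$.

*Step 1. Choice of a subspace on which $S$ vanishes.* For a unit vector $a\in C^{dn}$, put $e_1=(a,0)$ and, in case (H), also $e_2=(0,a)$. We can choose $a$ so that
$$
S(e_i,e_j)=0\qquad(1\le i,j\le d).\tag{8}
$$
Indeed, (8) is one quadratic equation on $CP^{n-1}$ in case (C), and three quadratic equations on $CP^{2n-1}$ in case (H).

For $T_k\in\mathcal O$, let $u$ be the unique unit vector with $a^tku=1$. In case (C), $u$ is uniformly distributed on the unit sphere of $C^n$. In case (H), it is uniformly distributed on the unit sphere of $a^\perp$. Let $l$ be the complex dimension of this space, so that $l=n$ or $l=2n-1$ respectively. Put $f_1(u)=(0,u)$ and, in case (H), also $f_2(u)=(-u,0)$.

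The vectors $e_i$ and $f_i(u)$ form a unitary basis of a $\Gamma$-invariant subspace $W_1(u)$. Let $W_2(u)$ be its orthogonal complement. Then $T_k=T_1(u)\oplus T_2$, where
$$
T_1(u)=\begin{pmatrix}0&I_d\\ I_d&0\end{pmatrix}.
$$
Given $u$, the distribution of $T_2$ is the invariant measure on the set (7) for $W_2(u)$. This follows from the invariance of $\nu$ under the unitary transformations fixing $a$ and $u$.

*Step 2. The upper bound.* Let $b(u)$ be the $d\times d$ matrix with entries $b_{ij}(u)=S(e_i,f_j(u))$. By (8),
$$
\big|\det\big(S|_{W_1(u)}-T_1(u)\big)\big|=|\det(I-b(u))|^2 .
$$
Let $\Phi(u)$ be the mean of $|\det(S-T_k)|$ for given $u$. It is a continuous function of $u$. Proposition 2.4, with $\nu_1$ a point mass, gives
$$
\Phi(u)\le m_{n-1}\,|\det(I-b(u))|^2.\tag{10}
$$

Each $b_{ij}$ is a linear functional of $u$. Since $S(e_i,\cdot)$ has norm at most one, we have $\sum_j\|b_{ij}\|^2\le1$ for each $i$. Write $\mathbb E$ for the mean over $u$. A linear functional $\beta$ on $C^l$ satisfies
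$$
\mathbb E|\beta|^2=\frac{\|\beta\|^2}{l},\qquad \mathbb E|\beta|^4=\frac{2\|\beta\|^4}{l(l+1)},
$$
and homogeneous polynomials of different degrees are orthogonal. So in case (C),
$$
\mathbb E|1-b|^2=1+\frac{\|b\|^2}{l}\le c_n:=1+\frac1l.\tag{11}
$$
In case (H) we have $\|\operatorname{tr}b\|\le2$. By the Cauchy–Schwarz inequality,
$$
\big(\mathbb E|\det b|^2\big)^{1/2}\le\big(\|b_{11}\|\|b_{22}\|+\|b_{12}\|\|b_{21}\|\big)\sqrt{\frac2{l(l+1)}}\le\sqrt{\frac2{l(l+1)}}.
$$
Therefore
$$
\mathbb E|\det(I-b)|^2=1+\mathbb E|\operatorname{tr}b|^2+\mathbb E|\det b|^2\le c_n:=1+\frac4l+\frac2{l(l+1)}.\tag{12}
$$
In both cases we obtain $F_n(S)=\mathbb E\,\Phi\le c_nm_{n-1}$.

*Step 3. The bound is attained on $\mathcal O$.* If $S\in\mathcal O$, then $b(u)=\beta(u)I_d$ for a functional $\beta$ of norm one. So equality holds in (11) or (12). Whenever $\beta(u)\ne1$, the reduced form $S'$ of Lemma 2.3 is unitary. It is also $\Gamma$-invariant, because $S$ and $T_1(u)$ are. By (7) and the induction hypothesis, equality holds in (10). Hence $F_n(S)=c_nm_{n-1}=m_n$.

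*Step 4. There are no other maximum points.* Suppose that $F_n(S)=m_n$. Then equality holds in (11) or (12), and by continuity it holds in (10) for every $u$. The first fact gives $\|\operatorname{tr}b\|=d$. So there is a unit vector $u_0$ with $S(e_i,f_i(u_0))=1$ for all $i$.

If $e,f$ are unit vectors with $S(e,f)=1$, then $S(e,\cdot)$ vanishes on $f^\perp$ and $S(f,\cdot)$ vanishes on $e^\perp$, since $\|S\|\le1$. It follows that
$$
S=T_1(u_0)\oplus S_2\quad\text{on }W_1(u_0)\oplus W_2(u_0).
$$
Now take $u=-u_0$. Then $b(u)=-I_d$ and $\Phi(u)=4^dF_{n-1}(S_2)$. Equality in (10) gives $F_{n-1}(S_2)=m_{n-1}$. By induction $S_2$ is unitary and $\Gamma$-invariant, and therefore $S\in\mathcal O$. ∎

*Remark 3.1.* Conditioning on one column is a familiar way to compute moments of characteristic polynomials of random unitary matrices (cf. [BHNY]). The choice (8) is what makes it sharp for an arbitrary $S$.

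## 4. Hamiltonian volume minimizing submanifolds in products

Throughout this section, $L=L_1\times\cdots\times L_r\subset M$ is as in the Main Theorem.

### 4.1. The volume inequality

From Theorem 2.7 and Lemmas 3.1–3.3, we immediately obtain:

**Theorem 4.1.** *$L$ is Hamiltonian volume minimizing in $M$.*

### 4.2. Uniqueness of the minimizer

Suppose that $L'=\varphi(L)$ has the same volume as $L$. Then equality holds throughout (5). The integrand in (4) is continuous, and the intersection number is locally constant on the open set of those $g$ for which the intersection is transverse. Hence
$$
F(S_{T_xL'})=m(\nu)\quad\text{for all }x\in L',\tag{13}
$$
$$
\#(L'\cap gL)=b(L)\quad\text{whenever }L'\text{ is transverse to }gL.\tag{14}
$$

Let $x\in L'$ and $P=T_xL'$, and write $T_xM=W_1\oplus\cdots\oplus W_r$ according to the factors. Let $\mathcal O_i\subset\mathcal U(W_i)$ be the orbit belonging to $L_i$. By (3), (13) and (6), every diagonal block $S_P|_{W_i}$ belongs to $\mathcal O_i$. These blocks are unitary, so the off-diagonal blocks of $S_P$ vanish. Thus
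$$
P=P_1\oplus\cdots\oplus P_r,\qquad S_{P_i}\in\mathcal O_i.\tag{15}
$$
Let $h$ be the second fundamental form of $L'$. Since $L'$ is Lagrangian, the cubic form $C(X,Y,Z)=\langle h(X,Y),JZ\rangle$ is totally symmetric.

**Lemma 4.2.** *The form $C$ is the direct sum of its restrictions $C_i$ to the $P_i$. If $L_i$ is of type (S), (C) or (H), then $C_i=0$.*

*Proof.* Take a curve in $L'$ starting at $x$ with velocity $X$. Carry the tangent planes of $L'$ back to $T_xM$ by parallel transport in $M$, and let $S_t$ be the resulting curve of forms. Parallel transport in a symmetric space is induced by elements of $G$. So (15) shows that $S_t\in\mathcal O_1\times\cdots\times\mathcal O_r$.

Let $Y,Z\in P$, and extend them along the curve as parallel fields of $L'$. Differentiating their constant inner product, we get
$$
\dot S_0(Y,Z)=-S_P(h(X,Y),Z)-S_P(Y,h(X,Z))=-2i\,C(X,Y,Z).
$$
Hence $C(X,\cdot,\cdot)$ is block diagonal for every $X$. By symmetry, $C=\bigoplus C_i$.

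In case (S), $C_i(X,Y,Z)=\alpha(X)\langle Y,Z\rangle$ for a one-form $\alpha$. Since $C_i$ is symmetric and $\dim P_i\ge2$, we have $\alpha=0$.

In cases (C) and (H), $C_i(X,\cdot,\cdot)$ is $\Gamma$-invariant. The group $\Gamma$ preserves $P_i$ and contains an element $\iota$ with $\iota^2=-1$. By invariance and symmetry, any two of the three numbers
$$
C_i(\iota X,Y,Z),\qquad C_i(X,\iota Y,Z),\qquad C_i(X,Y,\iota Z)
$$
have sum zero. So all three vanish, and $C_i=0$. ∎

For a factor of type (R), condition (15) does not restrict $P_i$, and we use (14) instead.

**Lemma 4.3.** *If $L_i$ is of type (R), then $C_i=0$.*

*Proof.* Otherwise there is $v\in P_i$ with $C(v,v,v)\ne0$. Consider the Lagrangian plane
$$
Q=Rv\oplus J(P\cap v^\perp).
$$
For $j\ne i$, its $j$-th component is $JP_j$, which is represented by $-S_{P_j}\in\mathcal O_j$. Moreover $\mathcal O_i=\mathcal U(W_i)$. Hence there is $g\in G$ with $x\in gL$ and $T_x(gL)=Q$. Note that $P\cap Q=Rv$.

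Choose Darboux coordinates $(q,p)$ centered at $x$ such that $gL=\{p=0\}$, $v=\partial/\partial q_1$, and the fibre $\{q=0\}$ is transverse to $P$. Near $x$, the submanifold $L'$ is the graph of $df$ for a function $f(q)$. This function has a critical point at $0$, and the kernel of its Hessian there is $Rv$.

Let $\gamma(t)$ be the point of this graph over $q=(t,0,\dots,0)$. Then $\gamma'(0)=v$ and
$$
\frac{\partial^3f}{\partial q_1^3}(0)=\frac{d^2}{dt^2}\Big|_{t=0}p_1(\gamma(t))=\operatorname{Hess}p_1(v,v)+dp_1(\nabla_t\gamma').
$$
The first term on the right vanishes, because $p_1=0$ on the totally geodesic submanifold $gL$. Since $dp_1=\pm\omega(v,\cdot)$ at $x$, the second term is $\pm C(v,v,v)\ne0$. By the splitting lemma, after a change of the coordinates $q$ we have
$$
f=f(0)+q_1^3+\sum_{j\ge2}\pm q_j^2 .
$$

Let $\chi$ be a cutoff function with small support which equals one near $0$. For small $\varepsilon>0$, the function $f+\varepsilon\chi q_1$ has no critical point in the chart. So there are a small neighborhood $U$ of $x$ and a Hamiltonian diffeomorphism $\psi$, compactly supported in $U$, such that
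$$
\psi(L')\cap gL\cap\overline U=\emptyset.
$$
This remains true when $g$ is replaced by any sufficiently close $g'\in G$.

A small rotation about $x$ makes $Q$ transverse to $P$, and a transverse intersection point persists under small perturbations. Hence we can choose $g'$ arbitrarily close to $g$ so that $g'L$ is everywhere transverse to $L'$ and meets it in $U$. Outside $U$ we have $\psi(L')=L'$. Thus $\psi(L')$ is transverse to $g'L$, and by (14)
$$
\#(\psi(L')\cap g'L)=b(L)-\#(L'\cap g'L\cap U)<b(L).
$$
This contradicts Proposition 2.5(a). ∎

By Lemmas 4.2 and 4.3, the closed connected submanifold $L'$ is totally geodesic. By (15), it has the same tangent plane at $x$ as some $gL$, and so $L'=gL$. We have proved

**Theorem 4.4.** *If $\varphi$ is a Hamiltonian diffeomorphism of $M$ and $\operatorname{Vol}(\varphi(L))=\operatorname{Vol}(L)$, then $\varphi(L)=gL$ for some $g\in G$.*

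Theorems 4.1 and 4.4 give the Main Theorem. For a single real projective space, the uniqueness is due to Iriyeh [I].

### 4.3. Some consequences

Every real form of a product of complex projective spaces is congruent to a product of real forms of types (R) and (C). Therefore we have:

**Corollary 4.5.** *Every real form of $CP^{n_1}\times\cdots\times CP^{n_r}$, with the Kaehler–Einstein metric, is Hamiltonian volume minimizing. It is the only minimizer in its Hamiltonian isotopy class, up to holomorphic isometries.*

**Corollary 4.6.** *Let $T^n$ be the product of equators in a product of $n$ unit spheres. Then $\operatorname{Vol}(\varphi(T^n))\ge(2\pi)^n$ for every Hamiltonian diffeomorphism $\varphi$. Equality holds if and only if $\varphi(T^n)$ is a product of great circles.*

We may also lift the result to Euclidean space by the symmetry reduction of [D]. Let the torus $T^r$ act on $C^{n_1+1}\times\cdots\times C^{n_r+1}$ by scalar multiplication on each factor, and set
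$$
\widehat L=\prod_{i=1}^r\big\{e^{\sqrt{-1}\,t}x:\ t\in R,\ x\in R^{n_i+1},\ |x|^2=n_i+1\big\}.
$$
This is an $H$-minimal Lagrangian submanifold ([O2], [D]). When all $n_i=1$, it is congruent to the Clifford torus in $C^{2r}$.

**Corollary 4.7.** *$\widehat L$ has the least volume among its images under the flows of time-dependent $T^r$-invariant Hamiltonians.*

*Proof.* Such a flow preserves the product of spheres containing $\widehat L$, and it induces a Hamiltonian flow on the quotient $\prod_i CP^{n_i}$. With the chosen radii, the quotient metric is Kaehler–Einstein. All orbits in the product of spheres are isometric, so the volume of an invariant submanifold is a fixed multiple of the volume of its quotient. The quotient of $\widehat L$ is $\prod_i RP^{n_i}$, and Theorem 4.1 applies. ∎

*Remark 4.1.* (i) The Einstein condition on $M$ enters the proof of the Main Theorem only through Proposition 2.5(a). The theorem therefore holds for any rescaling of the factors $M_i$ for which this Arnold–Givental inequality is available (cf. [Fr]).

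(ii) By Theorem 2.7, any further real form with $\kappa=1$ may be added to the list in the inequality of the Main Theorem. We have not determined $\kappa$ for the Cayley plane or for irreducible real forms of higher rank. It cannot always equal one, because some real forms are Hamiltonian unstable ([T], [O1]).

(iii) For $n\ge2$, the Clifford torus of $CP^n$ is not a real form and does not satisfy Proposition 2.5(b). Our results do not settle Oh's conjecture for this torus; see [G] for lower bounds in that case.

## References

[BHNY] P. Bourgade, C. Hughes, A. Nikeghbali and M. Yor, *The characteristic polynomial of a random unitary matrix: a probabilistic approach*, Duke Math. J. 145 (2008), 45–69.

[D] Y. Dong, *Hamiltonian-minimal submanifolds in Kaehler manifolds with symmetries*, arXiv preprint (2004).

[F] A. Floer, *Symplectic fixed points and holomorphic spheres*, Comm. Math. Phys. 120 (1989), 575–611.

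[Fr] U. Frauenfelder, *The Arnold–Givental conjecture and moment Floer homology*, Int. Math. Res. Not. 2004, 2179–2269.

[G] E. Goldstein, *Some estimates related to Oh's conjecture for the Clifford tori in $CP^n$*, arXiv:math/0311460.

[Ho] R. Howard, *The kinematic formula in Riemannian homogeneous spaces*, Mem. Amer. Math. Soc. 106 (1993), no. 509.

[I] H. Iriyeh, *Uniqueness of Hamiltonian volume minimizing Lagrangian submanifolds which are Hamiltonian isotopic to $RP^n$ in $CP^n$*, arXiv:math/0509091.

[IO] H. Iriyeh and H. Ono, *Almost all standard Lagrangian tori in $C^n$ are not Hamiltonian volume minimizing*, arXiv:1408.5576.

[IOS] H. Iriyeh, H. Ono and T. Sakai, *Integral geometry and Hamiltonian volume minimizing property of a totally geodesic Lagrangian torus in $S^2\times S^2$*, Proc. Japan Acad. Ser. A 79 (2003), 167–170; arXiv:math/0310432.

[IST] H. Iriyeh, T. Sakai and H. Tasaki, *Lagrangian Floer homology of a pair of real forms in Hermitian symmetric spaces of compact type*, J. Math. Soc. Japan 65 (2013), 1135–1151.

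[Le] H. V. Lê, *Application of integral geometry to minimal surfaces*, Internat. J. Math. 4 (1993), 89–111.

[N] Yu. A. Neretin, *Lectures on Gaussian integral operators and classical groups*, European Mathematical Society, 2011.

[O1] Y.-G. Oh, *Second variation and stabilities of minimal Lagrangian submanifolds in Kähler manifolds*, Invent. Math. 101 (1990), 501–519.

[O2] Y.-G. Oh, *Volume minimization of Lagrangian submanifolds under Hamiltonian deformations*, Math. Z. 212 (1993), 175–192.

[O3] Y.-G. Oh, *Floer cohomology of Lagrangian intersections and pseudo-holomorphic disks*, I and II, Comm. Pure Appl. Math. 46 (1993), 949–993 and 995–1012; Addendum, ibid. 48 (1995), 1299–1302; III, in *The Floer Memorial Volume*, Birkhäuser, 1995, 555–573.

[T] M. Takeuchi, *Stability of certain minimal submanifolds of compact Hermitian symmetric spaces*, Tohoku Math. J. 36 (1984), 293–314.

[TT] M. S. Tanaka and H. Tasaki, *The intersection of two real forms in Hermitian symmetric spaces of compact type*, J. Math. Soc. Japan 64 (2012), 1297–1332.

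[V] C. Viterbo, *Metric and isoperimetric problems in symplectic geometry*, J. Amer. Math. Soc. 13 (2000), 411–431.
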